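# Complete annihilation of fast-moving soliton trains for nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the focusing nonlinear Schrödinger equation on the line with nonlinearity $|u|^\alpha u$, $3<\alpha<4$. All its solitons are stable. We prove that a finite train of fast solitons can nevertheless be destroyed entirely by its own collision: the solution is a pure multi-soliton as $t\to-\infty$ and scatters to a free wave as $t\to+\infty$. Equivalently, a free wave can condense into solitons and leave no radiation. This happens for most trains of $N\gg1$ solitons whose velocities are spaced by a small multiple of $N^{\alpha/2-1}$. The proof rests on an explicit formula for the outcome of the collision.

*Keywords:* soliton train, multi-soliton, inelastic collision, scattering, nonlinear Schrödinger equations.

*Mathematics Subject Classification:* 35Q55 (35C08, 35B40, 35Q51).

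## 1 Introduction

This paper concerns the focusing nonlinear Schrödinger equation (NLS)
$$
i\partial_tu+\Delta u=-|u|^\alpha u=:-f(u),\qquad (t,x)\in\mathbb R\times\mathbb R,\quad \Delta=\partial_x^2. \tag{1.1}
$$
Our aim is to find out what a fast-moving train of solitons can become once its solitons have collided.

According to the *Soliton Resolution Conjecture*, a typical solution splits into solitons and a free wave as $t\to-\infty$, and again as $t\to+\infty$. The conjecture does not say how the two decompositions are related. The basic test case is a *multi-soliton*, which at one end of time consists of solitons only. We show that at the other end it may contain no soliton at all, even when the solitons are stable and their relative speeds are arbitrarily large. This is stated in Section 1.1. The collision itself is described in Section 1.2, and the proofs are outlined in Section 1.3.

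### 1.1 Annihilation of soliton trains

The ground state of frequency $\omega>0$ is
$$
Q_\omega(y)=\Big(\frac{\alpha+2}{2}\,\omega\Big)^{1/\alpha}\operatorname{sech}^{2/\alpha}\Big(\frac{\alpha\sqrt\omega}{2}\,y\Big).
$$
Given frequencies $\omega_j$, positions $x_j$, velocities $2\xi_j$ and phases $\gamma_j$, we put $Q_j=Q_{\omega_j}(\cdot-x_j)$ and
$$
\theta_j=\xi_jx-\xi_j^2t+\gamma_j,\qquad R_j=Q_j(x-2\xi_jt)\,e^{i\omega_jt+i\theta_j},\qquad R=\sum_{j=1}^NR_j .
$$
For $\alpha<4$, each soliton $R_j$ is orbitally stable [6].

Let us review what is known. Multi-solitons of non-integrable NLS were constructed by Merle [20] and Martel and Merle [18], and at high speeds by Côte and Le Coz [9] and Le Coz, Li and Tsai [15]. For uniqueness, see [8, 15]. These works control the solution at one end of time. Its behavior at the other end is the *collision problem*, surveyed in [17].

For $\alpha=2$ all collisions are elastic [24]. Without integrability, Abou Salem, Fröhlich and Sigal [1] proved that two fast solitons pass through each other almost unchanged, up to logarithmic times. Other two-soliton regimes were analyzed by Perelman [23] and Moutinho [21]. For the quartic Korteweg–de Vries equation, Martel and Merle [19] proved that two solitons of very different sizes survive their collision but leave a small nonzero residue. Liu and Yang [16] extended the inelasticity to all speed ratios.

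To our knowledge, no multi-soliton made of stable solitons was known to scatter in the opposite time direction. Connections between a soliton and a free wave are known when the soliton is unstable [3, 11], and they arise from its instability.

We consider trains of the following kind.

**Assumption A.** Fix $3<\alpha<4$, a compact set $K\subset(0,\infty)\times\mathbb R$ and a number $b>0$. Let
$$
\sigma=b^{-1}N^{\frac\alpha2-1},\qquad \lambda=N^{\varepsilon},\qquad \varepsilon=\frac{\alpha-3}{10}.
$$

- (Sizes and positions) The pairs $(\omega_j,x_j)$ are arbitrary points of $K$.
- (Velocities and phases) We have $\xi_j\in[\sigma j,\sigma j+\lambda]$ and $\gamma_j\in[0,2\pi]$.

We regard all the $\xi_j$ and $\gamma_j$ as independent, uniformly distributed random variables. A property holds *with high probability* if its probability tends to $1$ as $N\to\infty$, uniformly in the choice of the $(\omega_j,x_j)$.

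For large $N$ there is a unique solution $u\in C(\mathbb R,H^1)$ of (1.1) such that
$$
\|u(t)-R(t)\|_{H^1}=O(e^{-c_1\sigma|t|})\qquad\text{as }t\to-\infty, \tag{1.2}
$$
where $c_1=c_1(\alpha,K)>0$ (Lemma 3.1). Up to time reversal, it is the fast-moving multi-soliton of [15]. We write $\Sigma=\{g\in H^1:xg\in L^2\}$.

**Theorem 1.1 (Complete annihilation).** *There is $b_0=b_0(\alpha,K)$ with the following property. Under Assumption A with any fixed $b\ge b_0$, the multi-soliton (1.2) scatters with high probability: there is $u_+\in\Sigma$ such that*
$$
\lim_{t\to+\infty}\|e^{-it\Delta}u(t)-u_+\|_\Sigma=0 .
$$
*In particular, $\|u(t)\|_{L^\infty}=O(t^{-1/2})$ as $t\to+\infty$, and $\|u_+\|_{L^2}^2=\sum_j\|Q_j\|_{L^2}^2$.*

Replacing $u(t)$ by $\bar u(-t)$ gives the following statement.

**Corollary 1.2 (Complete condensation).** *Let $3<\alpha<4$. For every large $N$ there is a solution of (1.1) which scatters in $H^1$ as $t\to-\infty$ and converges in $H^1$ to a sum of $N$ solitons as $t\to+\infty$. The solitons can all be taken of the same size.*

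**Remark 1.3.** The minimal relative speed is about $2\sigma$, which tends to infinity with $N$. Thus no lower bound on relative speeds that is independent of $N$ can guarantee that even one soliton survives. By scaling, there are also annihilating multi-solitons of arbitrarily small $H^1$ norm.

**Remark 1.4.** The nonlinearity is long range for $\alpha\le2$ (see [2]), and the solitons are unstable for $\alpha\ge4$. The natural range for the theorem is therefore $2<\alpha<4$, and we reach only its upper half. We use $\alpha>3$ to have $f\in C^4$ and $\sigma\gg\sqrt N$. The range $2<\alpha\le3$ and higher dimensions are left open.

### 1.2 The collision formula

The collision takes place within the short interval $|t|\le t_1$, where
$$
t_1=N^{-\frac12-4\varepsilon}.
$$
Its effect is to multiply each soliton by a non-constant phase, as a lens would.

Let $\mathcal M$ be the set of probability measures on $[0,1]\times K$ whose first marginal is Lebesgue measure. This set is weakly compact. For $\nu\in\mathcal M$ and $\beta\in[0,1]$, define
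$$
\begin{aligned}
\rho(s,y)&=\int Q_\omega\big(y-x'+2(\beta-\beta')s\big)^2\,d\nu(\beta',\omega,x'),\\
\Phi_{\nu,\beta}(y)&=\Gamma\Big(2+\frac\alpha2\Big)\int_{\mathbb R}\rho(s,y)^{\alpha/2}\,ds .
\end{aligned}\tag{1.3}
$$
The last integral converges because $\rho\le C(1+|s|)^{-1}$.

**Theorem 1.5 (Collision formula).** *Under Assumption A with any fixed $b>0$, there are real functions $\varphi_1,\dots,\varphi_N$, independent of the random parameters, with the following properties.*

*(i) With high probability,*
$$
\Big\|u(t_1)-\sum_{j=1}^N\big(Q_je^{i\varphi_j}\big)(\cdot-2\xi_jt_1)\,e^{i\theta_j(t_1)}\Big\|_{L^2}\le N^{-\varepsilon/5}.
$$

*(ii) Suppose that, along a sequence $N\to\infty$, we have $j/N\to\beta$ and $\frac1N\sum_k\delta_{(k/N,\omega_k,x_k)}\rightharpoonup\nu$. Then $\varphi_j\to b\,\Phi_{\nu,\beta}$ locally uniformly.*

**Remark 1.6.** For small $b$, each soliton has changed by only $O(b)$ at time $t_1$. So $\sigma\sim N^{\alpha/2-1}$ is the scale on which these collisions pass from nearly elastic to totally inelastic. The error in (i) tends to zero although $\|u\|_{L^2}\sim\sqrt N$.

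### 1.3 Strategy of the proofs

Equation (1.1) has solitons of arbitrarily small $H^1$ norm. An error that is small in $H^1$ could therefore still hide solitons. To exclude this we estimate $u$ together with $Ju=(x+2it\partial_x)u$, using the perturbation result of Section 2.

Before the collision, we use the contraction argument of [15], with constants independent of $N$ (Section 3).

During the collision, the solitons add up to a wave of amplitude $\sqrt N$ that lasts for a time $1/(N\sigma)$. It produces a phase of order $N^{\alpha/2}/(N\sigma)=b$. In Section 4 we split the nonlinearity into this mean field and a fluctuation. We show that the fluctuation is negligible by counting resonances. We also show that the rare high peaks of the wave do not amplify errors.

After the collision, each packet oscillates so rapidly, for large $b$, that it falls under the small data scattering theory (Section 5).

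Several ingredients come from earlier work. Phase modulation between fast waves is familiar in geometric optics [4], and averaging over random phases leads to Hartree-type equations as in [10]. That a strong quadratic phase forces scattering is due to Cazenave and Weissler [7]. Simultaneous collisions of many fast solitons were studied for the integrable equation in [13]. We also use the Hoeffding–Efron–Stein decomposition [12], a step function argument as in [14], and a bilinear identity of Ozawa and Tsutsumi [22].

## 2 The perturbation argument

#### Preliminaries and notations

From now on $3<\alpha<4$ and $N$ is large. We write $A\lesssim B$ if $A\le CB$ with $C=C(\alpha,K,b)$. We write $A\lessapprox B$ if $A\lesssim(\log N)^CB$. We put $\langle t\rangle=(1+t^2)^{1/2}$, and $\|\cdot\|_p$ is the norm of $L^p(\mathbb R)$. The parameters satisfy
$$
\frac{N^{\alpha/2}}{N\sigma}=b,\qquad \frac N{\sigma^2}=b^2N^{3-\alpha}=b^2\lambda^{-10},\qquad \sigma t_1=\frac{\lambda}{b},\qquad \sqrt N\,\lambda t_1=\lambda^{-3}. \tag{2.1}
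$$
We fix $c=c(\alpha,K)>0$ such that $|Q_j^{(k)}(y)|\lesssim_k e^{-2c|y|}$ for all $j$ and $k$.

For a time interval $I$, let
$$
S(I)=L^\infty(I,L^2)\cap L^4(I,L^\infty),\qquad X(I)=L^\alpha(I,L^\infty).
$$
We use the following standard facts [5]. Equation (1.1) is globally well posed in $H^1$ and in $\Sigma$. The Strichartz estimate $\|e^{it\Delta}g\|_{S(\mathbb R)}\le C\|g\|_2$ holds. The operator $J=x+2it\partial_x=e^{it\Delta}xe^{-it\Delta}$ commutes with $i\partial_t+\Delta$, and $\|h\|_\infty^2\le|t|^{-1}\|h\|_2\|Jh\|_2$. Since $2<\alpha<4$, it follows that
$$
\|h\|_{X(I)}\le C\|(h,Jh)\|_{S(I)},\qquad\text{and}\qquad \|h\|_{X(I)}\le C\|h\|_{S(I)}\quad\text{if }I\subset[-1,1]. \tag{2.2}
$$

Define $F:\mathbb C^2\to\mathbb C^2$ by
$$
F(z,w)=\big(f(z),\ f_z(z)w-f_{\bar z}(z)\bar w\big).
$$
For $\mathsf D\in\{J,i\partial_x\}$ we have $(f(h),\mathsf Df(h))=F(h,\mathsf Dh)$. Hence, if $u$ solves (1.1), then $\mathbf u=(u,Ju)$ solves
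$$
(i\partial_t+\Delta)\mathbf u+F(\mathbf u)=0 .
$$

**Lemma 2.1.** *The map $F$ is $C^3$, and $|D^kF(Z)|\lesssim|Z|^{\alpha+1-k}$ for $k\le3$. Moreover, for $Z$, $Z_j$ and $h=(h_1,h_2)$ in $\mathbb C^2$,*
$$
|F(Z+h)-F(Z)|\le C(\alpha)\big(|Z|^\alpha+|h_1|^\alpha\big)|h|, \tag{2.3}
$$
$$
|D^3F(Z+h)-D^3F(Z)|\lesssim1+|Z|\qquad\text{if }|h|\lesssim1, \tag{2.4}
$$
$$
\Big|F\Big(\sum_jZ_j\Big)-\sum_jF(Z_j)\Big|\lesssim\Big(\sum_j|Z_j|\Big)^{\alpha-1}\sum_{j\ne k}|Z_j||Z_k|. \tag{2.5}
$$

*Proof.* The function $f$ is $C^4$ and homogeneous of degree $\alpha+1$, and the second component of $F$ is linear in $w$. This gives the derivative bounds and, with Young's inequality, (2.3).

The entries of $D^3F$ are combinations of $D^3f(z)$ and $D^4f(z)w$. Since $D^4f$ is homogeneous of degree $\alpha-3\in(0,1)$ and smooth away from $0$, it is globally Hölder continuous. This gives (2.4).

Finally, (2.5) follows by iterating the identity
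$$
F(A+B)-F(A)-F(B)=\int_0^1\!\!\int_0^1D^2F(sA+s'B)(A,B)\,ds\,ds'.\qquad\square
$$

**Proposition 2.2.** *There are $c_0,C_0>0$, depending only on $\alpha$, such that the following holds. Let $u\in C(\mathbb R,\Sigma)$ solve (1.1), and let $I$ be a closed interval with left endpoint $t_*$. Let $U=(U_1,U_2)\in C(I,L^2)\cap X(I)$ solve*
$$
(i\partial_t+\Delta)U+F(U)=H\in L^1(I,L^2).
$$
*Assume that $I\subset[-1,1]$ or $U_2=JU_1$. Assume also that $|U|^\alpha\le a(t)+w(t,x)$, where $a,w\ge0$ and*
$$
\|w\,e^{it\Delta}g\|_{L^1(I,L^2)}\le c_0\|g\|_2\qquad\text{for all }g\in L^2. \tag{2.6}
$$
*Define*
$$
\begin{aligned}
r(t)&=e^{i(t-t_*)\Delta}(\mathbf u-U)(t_*)+i\int_{t_*}^te^{i(t-s)\Delta}H(s)\,ds,\\
\delta&=\big(1+\|U\|_{X(I)}^\alpha\big)\,e^{C_0\|a\|_{L^1(I)}}\,\|r\|_{S(I)}.
\end{aligned}
$$
*If $\delta\le c_0$, then $\|\mathbf u-U\|_{S(I)}\le C_0\delta$.*

*Proof.* Let $\eta=\mathbf u-U$, $\mathcal N=F(\mathbf u)-F(U)$ and $Y(t)=\int_{t_*}^t\|\mathcal N\|_2\,ds$. Then
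$$
\eta-r=i\int_{t_*}^te^{i(t-s)\Delta}\mathcal N\,ds.
$$
On $[t_*,t]$, Minkowski's inequality gives $\|\eta-r\|_S\le CY(t)$ and $\|w(\eta-r)\|_{L^1L^2}\le Cc_0Y(t)$. By (2.3) and (2.2),
$$
Y(t)\le C\Big(\|U\|_X^\alpha\|r\|_S+\int_{t_*}^taY\,ds+c_0Y(t)+\big(\|r\|_S+Y(t)\big)^{\alpha+1}\Big).
$$
Take $c_0$ small. As long as $\|r\|_S+Y$ stays below a small constant, the last two terms contribute at most $\frac12(\|r\|_S+Y)$. Gronwall's lemma then gives $Y\le C\delta$. A continuity argument concludes the proof. $\square$

## 3 The incoming train

**Lemma 3.1.** *Let $c_1=c/4$. Under Assumption A, for large $N$ there is a unique solution satisfying (1.2). It belongs to $C(\mathbb R,\Sigma)$, and*
$$
\|\mathbf u(-t_1)-(R,JR)(-t_1)\|_2\le N^{-1}.
$$

*Proof.* For $t\le-t_1$, set
$$
\|h\|_{(t)}=\|h\|_2+\langle t\rangle^{-1}\|J(t)h\|_2+(N\sigma)^{-1}\|\partial_xh\|_2 .
$$
Then $\|e^{i(t-s)\Delta}h\|_{(t)}\le e^{t-s}\|h\|_{(s)}$ for $s\le t$, and $\|h\|_\infty\le N\sigma\|h\|_{(t)}$. We solve
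$$
\eta(t)=i\int_{-\infty}^te^{i(t-s)\Delta}\Big(f(R+\eta)-\sum_jf(R_j)\Big)ds \tag{3.1}
$$
in the ball $\sup_{t\le-t_1}e^{c_1\sigma|t|}\|\eta(t)\|_{(t)}\le1$.

We have
$$
|R_j|+\langle t\rangle^{-1}|JR_j|+(N\sigma)^{-1}|\partial_xR_j|\lesssim e^{-c|x-2\xi_jt|}.
$$
The points $2\xi_jt$ are at mutual distance at least $\sigma|t|\ge\lambda/b$. Hence these functions have a bounded sum, and (2.5) gives
$$
\Big\|f(R)-\sum_jf(R_j)\Big\|_{(t)}\lesssim N^2e^{-2c_1\sigma|t|}\le e^{-c_1\sigma|t|}.
$$
For $\eta,\eta'$ in the ball we have $N\sigma\|\eta\|_{(t)}\le1$, and likewise for $\eta'$. The chain rule then gives
$$
\|f(R+\eta)-f(R+\eta')\|_{(t)}\lesssim\|\eta-\eta'\|_{(t)}+\|\eta-\eta'\|_\infty\|\eta'\|_{(t)}\lesssim\|\eta-\eta'\|_{(t)}.
$$
Integration in time gains a factor $O(1/\sigma)$. So the right side of (3.1) is a contraction of the ball. The solution $u=R+\eta$ extends globally and has the stated properties.

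For uniqueness, take two solutions satisfying (1.2). Near $t=-\infty$ both are bounded in $L^\infty$ by a constant independent of $N$. The $L^2$ norm of their difference therefore grows at most at an exponential rate independent of $N$. It is also $O(e^{-c_1\sigma|t|})$, so it vanishes for large $N$. $\square$

## 4 The collision

In this section $|t|\le t_1$. We build an approximate solution, verify the hypotheses of Proposition 2.2, and prove Theorem 1.5.

#### The mean-field profile

Let $L=(\log N)^2$ and $q_j(y)=Q_j(y)\chi(y/L)$. Here $\chi\in C_c^\infty((-1,1))$, $0\le\chi\le1$, and $\chi=1$ on $[-\frac12,\frac12]$. Put
$$
y_j=x-2\sigma jt,\qquad m(t)=\min\Big(N,\ 1+\frac1{\sigma|t|}\Big).
$$
By (2.1),
$$
\sum_je^{-c|y_j|}\lesssim m(t),\qquad \int_{-t_1}^{t_1}m(t)^{\alpha/2}\,dt\lesssim1. \tag{4.1}
$$

Write $f_1=f_z+f_{\bar z}$ for the derivative of $f$ in the real direction. Define the deterministic functions
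$$
\begin{aligned}
V_j(t,x)&=\int_0^1\mathbb E\,f_1\Big(sq_j(y_j)+\sum_{k\ne j}q_k(y_k)e^{i\gamma_k}\Big)ds,\\
\phi_j(t,y)&=\int_{-t_1}^tV_j(t',y+2\sigma jt')\,dt'.
\end{aligned}\tag{4.2}
$$
They are real, by the symmetry $\gamma\mapsto-\gamma$.

By Khintchine's inequality and (4.1), the argument of $f_1$ and its $x$-derivatives are $O(\sqrt m)$ in $L^p(\mathbb P)$ for every finite $p$. Since $f_1$ is $C^3$ and homogeneous of degree $\alpha$, we obtain
$$
|\partial_x^kV_j|\lesssim m^{\alpha/2},\qquad |\partial_y^k\phi_j|\lesssim1\qquad(0\le k\le3). \tag{4.3}
$$

Our approximation of $\mathbf u$ is
$$
U=\sum_j\Psi_j,\qquad \Psi_j=A_j(t,y_j)e^{i\theta_j},\qquad A_j(t,y)=(1,y)\,q_j(y)e^{i\phi_j(t,y)}.
$$
The envelopes $A_j(t,y_j)$ are deterministic, and $|\partial_y^kA_j|\lesssim e^{-c|y|}$ for $k\le3$. The wave $\Psi_j$ depends only on $\zeta_j=(\xi_j,\gamma_j)$ and has mean zero. At each point, $U$ and its partial sums are $O(\sqrt m)$ in $L^p(\mathbb P)$ for every finite $p$.

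We claim that
$$
\mathbb E[F(U)\mid\zeta_j]=V_j\Psi_j. \tag{4.4}
$$
For the first component, this follows from (4.2), the identity $f(e^{i\gamma}z)=e^{i\gamma}f(z)$ and the fundamental theorem of calculus. For the second, write $\Psi_k=(\psi_k,y_k\psi_k)$. The same argument gives, for every real $h$,
$$
\mathbb E\Big[f\Big(\sum_ke^{ihy_k}\psi_k\Big)\,\Big|\,\zeta_j\Big]=e^{ihy_j}V_j\psi_j .
$$
Differentiating at $h=0$ proves the claim.

Since $i\partial_tA_j=-V_jA_j$, we get $(i\partial_t+\Delta)U+F(U)=H_1+H_2$, where
$$
\begin{aligned}
H_1&=\sum_j\big(\partial_y^2A_j+2i(\xi_j-\sigma j)\partial_yA_j\big)(t,y_j)\,e^{i\theta_j},\\
H_2&=F(U)-\sum_j\mathbb E[F(U)\mid\zeta_j].
\end{aligned}
$$
The terms of $H_1$ have $L^2$ norm $O(\lambda)$. At time $-t_1$ we have $\phi_j=0$, so $\|(R_j,JR_j)-\Psi_j\|_2\lesssim\lambda t_1$. The orthogonality of the $e^{i\gamma_j}$, Lemma 3.1 and (2.1) give
$$
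\mathbb E\|H_1\|_{L^1L^2}+\mathbb E\|(\mathbf u-U)(-t_1)\|_2\lesssim\sqrt N\lambda t_1+N^{-1}\lesssim\lambda^{-3}. \tag{4.5}
$$

#### The fluctuation

The term $H_2$ is large, and we must use its oscillation. For nonzero integers $l,l'$ and $p\in\mathbb R$, let
$$
\Omega_p(\xi,\xi')=(p+l\xi+l'\xi')^2-l\xi^2-l'\xi'^2 .
$$

**Lemma 4.1 (Counting resonances).** *Let $1/L\le M\le N$, and let $\mathcal B$ be a set of at most $3LM$ indices. Let $\mu$ be the sum of the laws of the $\xi_j$, $j\in\mathcal B$. If $n=|l|+|l'|\in\{2,3\}$, then for all $p,\tau\in\mathbb R$,*
$$
(\mu\otimes\mu)\{\tau\le\Omega_p\le\tau+\sigma M\}\lessapprox M^{n-2}(1+M/\lambda).
$$

*Proof.* An interval of length $h$ has $\mu$-measure at most
$$
C\min\big(N,\ h/\sigma+\min(1,h/\lambda)\big). \tag{4.6}
$$

Let $n=3$, say $|l|=2$. Then $\Omega_p$ is quadratic in $\xi$, with leading coefficient $l^2-l\ge2$. For fixed $\xi'$, the admissible $\xi$ lie in two intervals of length $O(\sqrt{\sigma M})$. These have measure $\lesssim1+\sqrt{M/\sigma}\lesssim1+M/\lambda$. Integrating in $\xi'$ gives the result.

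Let $n=2$. We claim that the admissible $\xi$ lie in two intervals of length $O(\sigma M/d(\xi'))$, where $d$ is the distance to a set of at most two points. Up to symmetry there are two cases.

- If $l=1$, then $\Omega_p$ is affine in $\xi$ with slope $2(p+l'\xi')$, and the claim follows.
- If $l=l'=-1$, then $\Omega_p-\tau=2\big(\xi-\frac{p-\xi'}2\big)^2+E(\xi')$, where $E$ is quadratic with leading coefficient $3/2$. The intervals have length $O(\sigma M|E(\xi')|^{-1/2})$. We have $|E|\ge d^2$ if $d$ is the distance to the real parts of the roots of $E$.

By (4.6), the measure to be estimated is therefore
$$
\lesssim\int\Big[\min\Big(N,\frac M{d(\xi')}\Big)+\min\Big(1,\frac{\sigma M}{\lambda\,d(\xi')}\Big)\Big]d\mu(\xi').
$$
Only $O(1)$ of the intervals $[\sigma k,\sigma k+\lambda]$ meet $\{d\le\sigma\}$. Since $\mu$ has density at most $1/\lambda$, they contribute $\lessapprox1+M/\lambda$. The others contribute $\lesssim\sum_{1\le k\le N}M/(\lambda k)\lessapprox M/\lambda$. $\square$

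**Lemma 4.2.** *We have*
$$
\mathbb E\Big\|\int_{-t_1}^te^{i(t-s)\Delta}H_2(s)\,ds\Big\|_{S([-t_1,t_1])}\lessapprox\lambda^{-1/2}.
$$

*Proof.* Split $[-t_1,t_1]$ into $O(\log N)$ intervals. The central one is $|t|\le T$, with $T=1/(N\sigma)$. On each of the others, $T\le|t|\le2T$ for some $T\ge1/(N\sigma)$.

Fix one such interval $\mathcal I$ and put $M=1/(\sigma T)\le N$. For a subinterval $I\subset\mathcal I$, write $\mathcal T_Ih=\int_Ie^{-it\Delta}h\,dt$. We first prove that
$$
\mathbb E\|\mathcal T_IH_2\|_2^2\lessapprox\frac{|I|}{T\lambda}. \tag{4.7}
$$

*Step 1: reduction to pairs of solitons.* Let $\mathbb E_j$ denote averaging in $\zeta_j$, and let $\Pi_j=1-\mathbb E_j$. These operators are commuting orthogonal projections. Expanding $\prod_j(\mathbb E_j+\Pi_j)$ decomposes any random function into orthogonal terms. Since $\mathbb EF(U)=0$, the function $H_2$ is the sum of those terms of $F(U)$ that contain at least two factors $\Pi$. Hence
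$$
\mathbb E\|\mathcal T_IH_2\|_2^2\le\sum_{j<k}\mathbb E\|\mathcal T_I\Pi_j\Pi_kF(U)\|_2^2. \tag{4.8}
$$

The function $\Pi_j\Pi_kF(U)$ vanishes unless $|y_j|\le L$ and $|y_k|\le L$. So only pairs with $|j-k|\le LM$ contribute. We may therefore assume $M\ge1/L$, and then $m\lessapprox M$ on $\mathcal I$.

Let $W=U-\Psi_j-\Psi_k$, which is independent of $\zeta_j$ and $\zeta_k$. By (2.4),
$$
F(U)=\sum_{n=0}^3\frac1{n!}D^nF(W)(\Psi_j+\Psi_k)^n+O(1+|W|).
$$
Each component of the sum is a combination of terms $G(W)B_{jk}e^{i(l\theta_j+l'\theta_k)}$. Here $G$ is a derivative of order $n$ of a component of $F$. The factor $B_{jk}$ is a deterministic product of $n$ components of the envelopes $A_j,A_k$ and their conjugates.

The operator $\Pi_j\Pi_k$ kills such a term if $ll'=0$, and leaves it unchanged otherwise. In the remaining terms, $n=|l|+|l'|\in\{2,3\}$. For these,
$$
G(W)=\mathbb E_j\mathbb E_kG(U)+O(1+|W|).
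$$
For $n=3$ this follows directly from (2.4). For $n=2$ it follows from Taylor's formula and (2.4), because $\Psi_j+\Psi_k$ has mean zero.

All the errors $O(1+|W|)$ in this expression for $\Pi_j\Pi_kF(U)$ are supported in $|y_j|\le L$. There are $\lessapprox NM$ pairs, so the errors contribute to (4.8) at most
$$
\lessapprox NM\cdot|I|^2M\lesssim\frac{|I|}T\,\frac N{\sigma^2}. \tag{4.9}
$$
Let $\widetilde U$ be an independent copy of $U$. By Jensen's inequality, it remains to bound finitely many sums of the form
$$
\sum_{0<|j-k|\le LM}\mathbb E\big\|\mathcal T_I\big[G(\widetilde U)B_{jk}e^{i(l\theta_j+l'\theta_k)}\big]\big\|_2^2. \tag{4.10}
$$
The factor $G(\widetilde U)$ is now the same for all pairs.

*Step 2: averaging over the velocities.* Cover the pairs in (4.10) by $O(N/M)$ sets $\mathcal B\times\mathcal B$, where each $\mathcal B$ consists of at most $3LM$ consecutive indices.

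Let $h\in L^2(I\times\mathbb R)$ be deterministic, with spatial Fourier transform $\hat h$. Plancherel's theorem gives
$$
\big\|\mathcal T_I\big[he^{i(l\theta_j+l'\theta_k)}\big]\big\|_2^2=C\int\Big|\int_Ie^{it\Omega_p(\xi_j,\xi_k)}\hat h(t,p)\,dt\Big|^2dp .
$$
If $g$ is supported in an interval of length $2T$, then every positive measure $\mu'$ satisfies
$$
\int|\hat g|^2\,d\mu'\lesssim T\,\sup_\tau\mu'\big([\tau,\tau+1/T]\big)\,\|g\|_2^2 .
$$
To see this, center the support of $g$ at $0$. On each interval of length $1/T$, bound $\sup|\hat g|^2$ by $CT\int|\hat g|^2+CT^{-1}\int|\hat g'|^2$, and then sum.

Since $1/T=\sigma M$, Lemma 4.1 yields
$$
\sum_{j\ne k\in\mathcal B}\mathbb E\big\|\mathcal T_I\big[he^{i(l\theta_j+l'\theta_k)}\big]\big\|_2^2\lessapprox TM^{n-2}\Big(1+\frac M\lambda\Big)\|h\|_{L^2_{t,x}}^2. \tag{4.11}
$$

We now insert the factors $B_{jk}$. Fix $j_0\in\mathcal B$ and use the coordinates $(t,y)$ with $y=y_{j_0}$. For $j,k\in\mathcal B$, the functions $B_{jk}$ are supported in a common set $\mathcal Z=\{t\in I,\ |y|\le CL\}$. By (4.3) and $TM^{\alpha/2}\le b$,
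$$
|\partial_yB_{jk}|\lesssim1,\qquad|\partial_t\partial_yB_{jk}|\lesssim L/T+m^{\alpha/2}\lessapprox1/T .
$$
If $t_I$ is the left endpoint of $I$, then
$$
B_{jk}(t,y)=\int_{-\infty}^y\partial_yB_{jk}(t_I,y')\,dy'+\int_{t_I}^t\int_{-\infty}^y\partial_t\partial_yB_{jk}(t',y')\,dy'\,dt'.
$$
Thus $B_{jk}$ is a superposition of the indicator functions of the sets $\mathcal Z\cap\{t\ge t',\,y\ge y'\}$. The weights are dominated, uniformly in $j$ and $k$, by one measure of total mass $\lessapprox1$.

By Minkowski's inequality, (4.11) remains true with $hB_{jk}$ in place of $h$ on the left and $\|h\|_{L^2(\mathcal Z)}$ on the right. We apply this to $h=G(\widetilde U)$, for which
$$
\mathbb E\|h\|_{L^2(\mathcal Z)}^2\lessapprox|I|M^{\alpha+1-n}.
$$
Summing over the sets $\mathcal B$, we find that (4.10) is
$$
\lessapprox\frac NM\,T|I|\,M^{\alpha-1}\Big(1+\frac M\lambda\Big)=\frac{|I|}T\,\frac N{\sigma^2}\Big(M^{\alpha-4}+\frac{M^{\alpha-3}}\lambda\Big).
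$$
Since $1/L\le M\le N$, this bound, (4.9) and (2.1) prove (4.7).

*Step 3: the Strichartz norm.* Let $\mathcal D_k$ be the partition of $\mathcal I$ into $2^k$ equal intervals. Expanding $t$ in binary, we write $\mathcal T_{\mathcal I\cap(-\infty,t)}H_2$ as a sum over $k\ge0$ of step functions of $t$. The $k$-th one takes values $\mathcal T_IH_2$, $I\in\mathcal D_k$, on disjoint intervals, and each $I$ is used at most once. Applying the Strichartz estimate on each step gives
$$
\big\|e^{it\Delta}\mathcal T_{\mathcal I\cap(-\infty,t)}H_2\big\|_{S(\mathbb R)}\lesssim\sum_{k\ge0}\Big(\sum_{I\in\mathcal D_k}\|\mathcal T_IH_2\|_2^2\Big)^{1/2}.
$$
By (4.7), each term of the series has expectation $\lessapprox\lambda^{-1/2}$. The $k$-th term is also at most $N^C2^{-k/2}$, because $\|H_2(t)\|_2\le N^C$. So only $O(\log N)$ terms matter. Summing over $k$ and over $\mathcal I$ proves the lemma. $\square$

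#### The high peaks

The natural bound for $\|U\|_X^\alpha$ is $(\log N)^{\alpha/2}$. Its exponential exceeds every power of $N$, so a direct use of Gronwall's lemma would fail. We treat the high peaks of $U$ through (2.6) instead.

**Lemma 4.3.** *With high probability, on $[-t_1,t_1]$ we have $\|U\|_X^\alpha\le(\log N)^3$ and $|U|^\alpha\le a(t)+w(t,x)$, where $\|a\|_{L^1}\lesssim(\log N)^{1/2}$ and $w$ satisfies (2.6).*

*Proof.* The diameter of the support of $U(t)$ and its Lipschitz constant are at most $N^C$. Hoeffding's inequality on a grid of $N^{C'}$ points therefore gives
$$
\mathbb E\|U(t)\|_\infty^\alpha\lesssim\big(m(t)\log N\big)^{\alpha/2}.
$$
The first assertion follows from (4.1) and Markov's inequality.

Let $t_0=(\log N)^5/(N\sigma)$. For $|t|>t_0$, take $a=\|U(t)\|_\infty^\alpha$ and $w=0$. The expected integral of $a$ over this region is $\lesssim(\log N)^{5-2\alpha}$, which tends to $0$.

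For $|t|\le t_0$, let $\Lambda=(\log N)^{1/8}$ and take
$$
a=(\Lambda\sqrt m)^\alpha,\qquad w=(\Lambda\sqrt m)^{\alpha-60}|U|^{60}.
$$
Then $|U|^\alpha\le a+w$, and $\int a\lesssim(\log N)^{1/2}$ by (4.1). Put $P=m^{-60}|U|^{120}$ and
$$
\Theta=\sup_{\|g\|_2=1}\int_{-t_0}^{t_0}\!\int P\,|e^{it\Delta}g|^2\,dx\,dt.
$$
For $\|g\|_2=1$, the Cauchy–Schwarz inequality gives
$$
\|we^{it\Delta}g\|_{L^1L^2}^2\le2t_0\,\Lambda^{2\alpha-120}N^\alpha\,\Theta.
$$
We claim that
$$
\mathbb E\,\Theta\lesssim\frac{(\log N)^8}{N\sigma}. \tag{4.12}
$$
Given (4.12), the right side of the previous inequality has expectation $\lesssim(\log N)^{13+(\alpha-60)/4}$, by (2.1). This tends to $0$, and the lemma follows.

To prove (4.12), expand $P=\sum_\kappa P_\kappa e^{i\kappa\cdot\theta}$. The sum runs over $\kappa\in\mathbb Z^N$ with $|\kappa|:=\sum_j|\kappa_j|\le120$, and the coefficients $P_\kappa$ are deterministic. Each term of $P_\kappa$ contains $60-|\kappa|/2$ pairs of equal indices whose phases cancel. Summing over these by (4.1), we get
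$$
|P_\kappa|+|\partial_xP_\kappa|\lesssim m^{-|\kappa|/2}\prod_je^{-c|\kappa_j||y_j|}.
$$

Let $n_\kappa=\sum_jj\kappa_j$. Write $\kappa$ as a signed sum of $|\kappa|$ basis vectors. Sum first over the index of one of them, and then over the others using (4.1). For any $h:\mathbb Z\to[0,\infty)$, this gives
$$
\sum_{\kappa\ne0}\big(|P_\kappa|^2+|\partial_xP_\kappa|^2\big)h(n_\kappa)\lesssim\frac1m\,\sup_{\#E\le N}\sum_{n\in E}h(n). \tag{4.13}
$$

For $|t|\le t_0$ we have $m\ge N(\log N)^{-5}$, and $P$ is supported in $|x|\lesssim(\log N)^5$. Split $P=P_0+P'+P''$. Here $P'$ contains the terms with $\kappa\ne0$ and $n_\kappa=0$, and $P''$ those with $n_\kappa\ne0$. Different terms are orthogonal in $L^2(\mathbb P)$.

We have $P_0\lesssim1$. In $P'$ we have $|\kappa\cdot\xi|\lesssim\lambda$, so (4.13) gives $\mathbb E\|P'(t)\|_{H^1}^2\lessapprox\lambda^2/N$. These two parts contribute $O(t_0)$ to $\mathbb E\,\Theta$.

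In $P''$ we have $|\kappa\cdot\xi|\ge\sigma|n_\kappa|/2$. Using $\|e^{ikx}g\|_{H^{-1/2}}\lesssim\langle k\rangle^{-1/2}\|g\|_{H^1}$ and (4.13), we obtain
$$
\mathbb E\|P''\|_{L^2([-t_0,t_0],H^{-1/2})}^2\lesssim t_0\,\frac{(\log N)^{11}}{N\sigma}=\frac{(\log N)^{16}}{(N\sigma)^2}.
$$
Finally, we use the identity [22]
$$
\big\||\partial_x|^{1/2}|e^{it\Delta}g|^2\big\|_{L^2(\mathbb R^2)}=C\|g\|_2^2.
$$
Together with the Strichartz estimate, it bounds $|e^{it\Delta}g|^2$ in $L^2([-1,1],H^{1/2})$ by $C\|g\|_2^2$. Duality now gives (4.12). $\square$

*Proof of Theorem 1.5.* Apply Proposition 2.2 on $[-t_1,t_1]$. By (4.5) and Lemma 4.2, $\|r\|_S\le\lambda^{-1/3}$ with high probability. By Lemma 4.3, the other factors in $\delta$ are $N^{o(1)}$. Hence, with high probability,
$$
\|\mathbf u(t_1)-U(t_1)\|_2\le\lambda^{-1/4}. \tag{4.14}
$$

Set $\varphi_j=\phi_j(t_1,\cdot)$. Each term of the sum in (i) differs from $\psi_j(t_1)$ by $O(\lambda t_1)$ in $L^2$. As in (4.5), the total difference has expected norm $O(\lambda^{-3})$. This proves (i).

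For (ii), fix $s$ and $y$, and put $t=s/(N\sigma)$ and $x=y+2\sigma jt$. Then $y_k=y+2(j-k)s/N$. By the Lindeberg central limit theorem, the argument of $f_1$ in (4.2), divided by $\sqrt N$, converges in law to a rotation invariant complex Gaussian $Z$ with $\mathbb E|Z|^2=\rho(s,y)$. All moments are bounded, so
$$
N^{-\alpha/2}V_j(t,x)\to\mathbb Ef_1(Z)=\Big(1+\frac\alpha2\Big)\mathbb E|Z|^\alpha=\Gamma\Big(2+\frac\alpha2\Big)\rho(s,y)^{\alpha/2}.
$$
Moreover, $dt=bN^{-\alpha/2}ds$ and $|V_j|\lesssim1+N^{\alpha/2}\langle s\rangle^{-\alpha/2}$. The region $|s|\ge s_0$ therefore contributes $O(t_1+s_0^{1-\alpha/2})$ to $\varphi_j(y)$. Dominated convergence on $|s|\le s_0$, followed by $s_0\to\infty$, gives $\varphi_j(y)\to b\,\Phi_{\nu,\beta}(y)$. By (4.3) the convergence is locally uniform. $\square$

## 5 The outgoing waves

We first show that each packet leaving the collision scatters when $b$ is large. We then superpose the packets.

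**Lemma 5.1.** *As $b\to\infty$,*
$$
\big\|e^{it\Delta}\big(Q_\omega(\cdot-x')e^{ib\Phi_{\nu,\beta}}\big)\big\|_{X([0,\infty))}\to0,
$$
*uniformly in $(\omega,x')\in K$, $\nu\in\mathcal M$ and $\beta\in[0,1]$.*

*Proof.* The function $\log Q_\omega$ extends holomorphically to a strip around $\mathbb R$, with bounded derivative. On a narrower strip, which can be chosen uniformly over $K$, we thus have $|\arg Q_\omega^2|\le\pi/4$ and $|Q_\omega(y)|\le2Q_\omega(\operatorname{Re}y)$.

On this strip, the function $\rho$ in (1.3) has positive real part and is $O(\langle s\rangle^{-1})$. Hence the functions $\Phi_{\nu,\beta}$ are holomorphic and uniformly bounded there. They depend continuously on $(\nu,\beta)$, pointwise and therefore in $C^2_{\rm loc}(\mathbb R)$.

On $\mathbb R$, the function $\Phi_{\nu,\beta}$ is positive and tends to $0$ at infinity, by dominated convergence. So it is not affine, and the zeros of $\Phi_{\nu,\beta}''$ are isolated.

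By compactness, it suffices to consider a sequence $b\to\infty$ along which the other parameters converge. Let $\Phi$ be the limiting phase, and let $g_b$ denote the data in the statement.

Given $0<\delta<1$, choose a finite union of compact intervals on which $\Phi''\ne0$, and outside which $\int|g_b|\le\delta$. We have
$$
e^{it\Delta}g_b(x)=(4\pi it)^{-1/2}\int e^{i(x-y)^2/4t}g_b(y)\,dy .
$$
For $t\ge\delta$ and large $b$, the second derivative of the total phase is at least $c_\delta b$ in modulus on the chosen intervals. Van der Corput's lemma gives
$$
\|e^{it\Delta}g_b\|_\infty\le Ct^{-1/2}\big(\delta+C_\delta b^{-1/2}\big),\qquad t\ge\delta.
$$
On $[0,\delta]$ we use the Strichartz and Hölder inequalities. Altogether,
$$
\limsup_{b\to\infty}\|e^{it\Delta}g_b\|_{X([0,\infty))}\le C\big(\delta^{\frac1\alpha-\frac14}+\delta^{\frac12}\big).
$$
Let $\delta\to0$. $\square$

Let $g_j$ be the solution of (1.1) with $g_j(0)=Q_je^{i\varphi_j}$, and let $\mathbf g_j=(g_j,Jg_j)$. These functions are deterministic.

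**Lemma 5.2.** *There is $b_0=b_0(\alpha,K)$ such that, for $b\ge b_0$, large $N$, all $j$ and all $t\ge0$,*
$$
\|\mathbf g_j(t)\|_{H^2}\lesssim1,\qquad|\mathbf g_j(t,y)|\lesssim\langle t\rangle^{-1/2}\big\langle y/\langle t\rangle\big\rangle^{-1}. \tag{5.1}
$$

*Proof.* We have $\|\mathbf g_j(0)\|_2\le A$, where $A=A(\alpha,K)$ does not depend on $b$. Let $Y=\|g_j\|_{X([0,t])}$. Gronwall's lemma gives $\|\mathbf g_j(t)\|_2\le Ae^{CY^\alpha}$. Duhamel's formula and (2.2) then give
$$
Y\le\|e^{it\Delta}g_j(0)\|_{X([0,\infty))}+CAY^\alpha e^{CY^\alpha}.
$$
By continuity, there is $\delta_0=\delta_0(\alpha,K)$ such that $\|g_j\|_{X([0,\infty))}\le2\delta_0$ whenever the first term on the right is at most $\delta_0$.

Choose $b_0$ so that the norm in Lemma 5.1 is at most $\delta_0/2$ for $b\ge b_0$, and fix such a $b$. Take any sequence of trains and indices $j$ with $N\to\infty$. By compactness, Theorem 1.5(ii) and dominated convergence, along a subsequence we have
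$$
g_j(0)\to Q_\omega(\cdot-x')e^{ib\Phi_{\nu,\beta}}\qquad\text{in }L^2(\langle y\rangle^2dy).
$$
By (2.2), the free evolutions converge in $X$. So the smallness condition holds for all $j$ once $N$ is large.

Let $E_k(t)$ be the sum of the norms $\|\mathsf D_1\cdots\mathsf D_ng_j(t)\|_2$ over $0\le n\le k$ and $\mathsf D_i\in\{J,i\partial_x\}$. By (4.3), $E_3(0)\lesssim1$. This regularity persists, since $f\in C^4$. We use the chain rule for the $\mathsf D_i$ and the inequality
$$
\|h\|_\infty\lesssim\langle t\rangle^{-1/2}\big(\|h\|_{H^1}+\|Jh\|_2\big). \tag{5.2}
$$
They give, in the integrated sense,
$$
E_1'\lesssim\|g_j\|_\infty^\alpha E_1,\qquad E_k'\lesssim\langle t\rangle^{-\alpha/2}E_{k-1}^\alpha E_k\quad(k=2,3).
$$
Hence $E_3\lesssim1$, which contains the first bound in (5.1). The second follows from (5.2) and $|yh|\le|Jh|+2t|\partial_yh|$, applied to $h=g_j$ and $h=Jg_j$. $\square$

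*Proof of Theorem 1.1.* Let $b\ge b_0$. For $t\ge t_1$, define
$$
U^+(t,x)=\sum_j\mathbf g_j(t,x-2\xi_jt)\,e^{i\theta_j}.
$$
By Galilean invariance, each term solves $(i\partial_t+\Delta)Z+F(Z)=0$, and $U_2^+=JU_1^+$.

We first compare $U^+$ with $\mathbf u$ at time $t_1$. By (5.1) and the equation, $\partial_t\mathbf g_j$ and $\partial_y\mathbf g_j$ are bounded in $L^2$. Also, $\mathbf g_j(0,y)=(1,y)Q_je^{i\varphi_j}$. So the $j$-th term of $U^+(t_1)$ differs from $\Psi_j(t_1)$ by $O(\lambda t_1)$ in $L^2$. The orthogonality of the $e^{i\gamma_j}$ and (4.14) give, with high probability,
$$
\|\mathbf u(t_1)-U^+(t_1)\|_2\le2\lambda^{-1/4}. \tag{5.3}
$$

Next we estimate $H^+=(i\partial_t+\Delta)U^++F(U^+)$. Put
$$
h_j=\big\langle(x-2\xi_jt)/\langle t\rangle\big\rangle^{-1},\qquad\ell(t)=\sigma t/\langle t\rangle\gtrsim\lambda .
$$
In the variable $x/\langle t\rangle$, the centers of $h_j$ and $h_k$ are at distance at least $\ell|j-k|$. Therefore
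$$
\sum_jh_j\lesssim1+\frac{\log N}\ell\lesssim1,\qquad h_jh_k\lesssim\frac{h_j+h_k}{\ell\,|j-k|}\quad(j\ne k),
$$
and
$$
\int h_jh_k\,dx\lesssim\langle t\rangle\,\frac{\log(2+|j-k|)}{1+|j-k|}.
$$
The last bound gives $\|\sum_jh_j\|_2\lessapprox\sqrt{N\langle t\rangle}$. By (5.1) and (2.5),
$$
\|U^+(t)\|_\infty\lesssim\langle t\rangle^{-1/2},\qquad\|H^+(t)\|_2\lessapprox\langle t\rangle^{-\alpha/2}\,\frac{\sqrt N}{\ell(t)}.
$$
Consequently, $\|H^+\|_{L^1([t_1,\infty),L^2)}\lessapprox\sqrt N/\sigma$, which tends to $0$ by (2.1).

On the event (5.3), apply Proposition 2.2 on $[t_1,\infty)$ with $a=\|U^+(t)\|_\infty^\alpha$ and $w=0$. It shows that $\mathbf u-U^+\in S([t_1,\infty))$. By (2.2), $u\in X([t_1,\infty))$.

For $\mathsf D\in\{1,J,i\partial_x\}$ we have $\|\mathsf Df(u)\|_2\lesssim\|u\|_\infty^\alpha\|\mathsf Du\|_2$. By Gronwall's lemma, $\|\mathsf Du(t)\|_2$ is bounded on $[t_1,\infty)$. Hence $e^{-it\Delta}f(u)\in L^1([t_1,\infty),\Sigma)$, and $e^{-it\Delta}u(t)$ converges in $\Sigma$ as $t\to+\infty$.

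The decay of $\|u(t)\|_\infty$ follows from (5.2). The value of $\|u_+\|_2$ follows from (1.2) and the conservation of mass. $\square$
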